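\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand\PG{\mathrm{PG}}
\newcommand\Fp{\mathbb F_p}
\newcommand\Fb{\overline{\mathbb F}_p}
\newcommand\cO{\mathcal O}
\newcommand\cX{\mathcal X}
\newcommand\cA{\mathcal A}
\newcommand\fm{\mathfrak m}
\newcommand\fa{\mathfrak a}
\newcommand\fp{\mathfrak p}
\newcommand\II{\mathrm{II}}
\newcommand\lct{\operatorname{lct}}

\begin{document}
\title{Pseudo-ovals in large characteristic are pseudo-conics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

AMS codes: 51E21, 51E12, 51E23.

Keywords: pseudo-oval, conic, Bruck-Bose representation, translation generalised quadrangle, polynomial method

\begin{abstract}
A pseudo-oval of $\PG(3n-1,q)$ is a set of $q^n+1$ subspaces of dimension $n-1$, any three of which span the whole space. For $q$ odd, it is a long-standing problem whether every pseudo-oval comes from a conic of $\PG(2,q^n)$. We prove that this is so for pseudo-ovals of order $p^n$, for every $n$ and every prime $p$ that is sufficiently large in terms of $n$. Nothing is assumed about the spreads or the automorphisms of the pseudo-oval. It follows that the translation generalised quadrangles and the elation Laguerre planes of these orders are classical.
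\end{abstract}

\section{Introduction}

Let $\mathcal S$ be a spread of $(n-1)$-spaces in the hyperplane at infinity of $\PG(2n,q)$. The construction of Andr\'e \cite{andre} and of Bruck and Bose \cite{BB} turns the affine points into a translation plane of order $q^n$, whose lines are the affine $n$-spaces through the elements of $\mathcal S$. For $n=2$ and odd $q\ge7$, Barwick and Jackson \cite{BJ} gave conditions on a set of $q^2$ affine points that force it to be the affine part of a conic in a Desarguesian plane. Most of their work goes into recovering the field, in the form of a regular spread. Segre's theorem \cite{segre} then supplies th]e conic. In this article we recover the field for a more general object.

A {\em pseudo-oval} of $\PG(3n-1,q)$ is a set of $q^n+1$ subspaces of dimension $n-1$, any three of which span the whole space \cite{thas71}. Its {\em order} is $q^n$. Field reduction of a non-degenerate conic of $\PG(2,q^n)$ gives an example, called a {\em pseudo-conic}. Each element $X$ of a pseudo-oval lies in a unique $(2n-1)$-space $T$ disjoint from the other elements, its {\em tangent space}. For $q$ odd, $X$ and the other tangent spaces cut out a spread of $T$, and a $2n$-space through $T$ meets the other elements in $q^n$ affine points. For a pseudo-conic with $n=2$, these are the spread and the pointset of \cite{BJ}.

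The problem is whether Segre's theorem survives in this setting: is every pseudo-oval of odd order a pseudo-conic? See \cite{HT} for a recent survey. Apart from $n=1$ and small orders, the published results known to us all assume some further structure. The answer is yes if projecting from one element gives a regular spread \cite{CTW}, if the triangles of elements are in perspective with their tangent triangles \cite{thas11}, if $n=2$ and the elements lie on a non-singular hyperbolic quadric \cite{ST}, or if there is an insoluble transitive collineation group \cite{BP}. Pseudo-ovals on the elliptic quadric of $\PG(5,q)$ are studied in \cite{BMS}.

We work over the prime field, with vector space dimensions. Let $p$ be an odd prime, and put
\[
V=\Fp^{3n},\qquad s=p^n,\qquad m=n(p-1)/2 .
\]
Let $\cO=\{X_0,\dots,X_s\}$ be a pseudo-oval of $\PG(V)$ with tangent spaces $T_0,\dots,T_s$. Let $\Omega=\bigcup_k X_k$, a set of $s^2$ vectors, and let $\chi(z)=|\{k:z\in T_k\}|-1$ for $z\in V$. A {\em slice} is a set $C=\Omega\cap(v+T_i)$ with $v\notin T_i$. It consists of one vector from each $X_k$, $k\ne i$, and there are $s^2-1$ slices. Write $\eta$ for the quadratic character of $\Fp$. The next lemma, proved in Section~\ref{sec:comb}, contains the combinatorial facts that we use.

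\begin{lemma}\label{lem:comb}
\begin{enumerate}
\item We have $\chi=0$ on $\Omega\setminus\{0\}$ and $\chi=\pm1$ off $\Omega$. The spaces $T_k^\perp$ form a pseudo-oval $\cO^*$ in $V^*$, with tangent spaces $X_k^\perp$.
\item An affine subspace of dimension at most $2n$ contains at most $2s$ vectors of $\Omega$.
\item Let $C\subset v+T_i$ be a slice. Every vector of $T_i\setminus X_i$ is a difference of two points of $C$ in exactly one way, and no other non-zero vector is such a difference. Further, $\sum_{z\in C}P(z)=0$ for every polynomial $P$ over $\Fp$ of degree less than $m$.
\item Let $x\in X_k$ and $y\in X_l$ be non-zero, $k\ne l$. Then $\chi(\lambda x+\mu y)=\eta(\lambda\mu)^n\chi(x+y)$ for $\lambda,\mu\in\Fp^*$. If $w$ runs over a coset of $X_k$ not in $T_k$, then $\chi(w)$ vanishes once, $\sum\chi(w)=0$, and $\sum\chi(w)\chi(w+x)=-1$.
\end{enumerate}
\end{lemma}

Our main result answers the question in every dimension, once the characteristic is large.

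\begin{theorem}\label{main}
For each $n\ge1$ there is a number $p_0(n)$ such that, for every prime $p>p_0(n)$, every pseudo-oval of $\PG(3n-1,p)$ is a pseudo-conic. More generally, if $q=p^h$ and $p>p_0(nh)$, then every pseudo-oval of $\PG(3n-1,q)$ is a pseudo-conic.
\end{theorem}

The standard correspondences in \cite[Section 8.7]{PT} and \cite{steinke} give the following consequence.

\begin{corollary}
Let $s=p^n$ with $p>p_0(n)$. Every translation generalised quadrangle of order $(s,s)$ is isomorphic to $Q(4,s)$, and every elation Laguerre plane of order $s$ is Miquelian.
\end{corollary}

The proof of Theorem~\ref{main} occupies Section~\ref{sec:main}. By Lemma~\ref{lem:comb}(3), no polynomial of degree less than $m$ is non-zero at exactly one point of a slice. We show that such a polynomial exists unless $\cO$ is a pseudo-conic. Theorem~\ref{thm:leaf} finds a variety of bounded degree in an arbitrary pointset, and Theorem~\ref{thm:key} is our tool for isolating a point on it. In Theorems~\ref{thm:cover} and~\ref{thm:dense} we show that $\Omega$ is almost exactly the set of rational points of one variety of dimension $2n$. Theorem~\ref{thm:contact} identifies the tangent spaces of this variety with the $T_k$. Theorem~\ref{thm:join} shows that it is a join of $n$ plane curves, and this gives the field.

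Several ideas come from earlier work. The parity argument in Lemma~\ref{lem:comb}(3) adapts that of Bagchi, Brouwer and Wilbrink \cite{BBW} for antiregular points. Passing from flat character sums to vanishing power sums is familiar for planar and bent functions \cite{gluck,hou,BeBe}, and the evaluation of the sum in part (4) follows \cite{KSW}. The auxiliary polynomials $G(x,x^p)$ are those of the Stepanov method, as in \cite{SV}, and we take Frobenius roots as in \cite{HH}. The proof of Theorem~\ref{thm:key} is modelled on minimal log canonical centres \cite{kawamata} and splitting primes \cite{AE}.

\section{Proof of Lemma~\ref{lem:comb}}\label{sec:comb}

Part 1 is well known \cite[Section 8.7]{PT}, and we recall the argument. The other elements and $T_k$ project to a spread of $V/X_k$. So, for each $k$, a vector $z\notin\Omega$ lies either in $T_k$ or in exactly one space $X_k+X_l$. As $s+1$ is even, $z$ lies in an even number of tangent spaces. Hence the $s^2-s$ vectors of $T_k\setminus X_k$ are covered by the $s$ spaces $T_k\cap T_l$ of dimension $n$, and each is covered once. Thus $z$ lies in $0$ or $2$ tangent spaces, and any three tangent spaces meet trivially. This proves part 1.

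Let $\Omega^*$ and $\chi^*$ be the objects attached to $\cO^*$. Let $\omega=e^{2\pi i/p}$, and put $\widehat f(\xi)=\sum_z f(z)\omega^{\xi(z)}$. Summing the transforms of the subspaces $X_k$ and $T_k$ gives
\begin{equation}\label{eq:fourier}
\widehat{1_\Omega}=s\chi^*,\qquad \widehat\chi=s^2\,1_{\Omega^*}.
\end{equation}
If $U$ is an affine subspace of dimension at most $2n$, then $|U\cap\Omega|$ is an average of at least $s$ terms $\widehat{1_\Omega}(\xi)$, multiplied by roots of unity. One term is $s^2$ and the others have modulus at most $s$. This proves part 2.

For part 3, let $w\in T_i\setminus X_i$, and let $N(w)$ be the number of $x\in C$ with $x-w\in C$. By part 1, $1_\Omega\equiv\sum_k1_{T_k}\pmod 2$ on non-zero vectors. So
\[
N(w)\equiv\sum_{k,l}|(v+T_i)\cap T_k\cap(w+T_l)|\pmod2 .
\]
A term is $0$ if $k=i$ or $l=i$, and is $1$ if $i,k,l$ are distinct. If $k=l\ne i$, it is $s$ for the unique such $k$ with $w\in T_k$, and is $0$ otherwise. Hence $N(w)$ is odd. All $s(s-1)$ differences of distinct points of $C$ lie in $T_i\setminus X_i$, so $N(w)=1$. It follows that
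\begin{equation}\label{eq:flat}
|\widehat{1_C}(\xi)|^2=s\quad\mbox{if }\xi\notin X_i^\perp,
\end{equation}
and that $|\widehat{1_C}(\xi)|^2$ is $0$ or $s^2$ otherwise. The ideal $(\omega-1)$ is the only prime of $\mathbb Z[\omega]$ above $p$, so every $\widehat{1_C}(\xi)$ is divisible by $(\omega-1)^m$. The same then holds for $\sum_{z\in C}\prod_{j=1}^d(\omega^{\xi_j(z)}-1)$, for any $\xi_1,\dots,\xi_d\in V^*$. If $d<m$, divide by $(\omega-1)^d$ and reduce modulo $\omega-1$ to get $\sum_{z\in C}\prod_j\xi_j(z)=0$. This proves part 3.

For part 4, each coset of $X_k$ not in $T_k$ contains exactly one vector $y\in\Omega$. Put $M(x)=\chi(y+x)$ for $x\in X_k$. For $b\in X_k^*$, (\ref{eq:fourier}) shows that $\widehat M(b)$ is the sum of $\omega^{-\xi(y)}$ over the $\xi\in\Omega^*$ that restrict to $b$. So $\widehat M(0)=0$, and (\ref{eq:flat}) for $\cO^*$ gives $|\widehat M(b)|^2=s$ for $b\ne0$. This gives the two sums in the statement.

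Let $g=\sum_{a\in\Fp}\omega^{a^2}$ and $b\neq0$. Then $\widehat M(b)/g^n$ is an algebraic integer whose conjugates have modulus $1$, so it equals $\pm\omega^c$. Both $g$ and $\widehat M(b)$ are congruent to $1$ modulo $2$, so $\omega^c=1$. Applying $\omega\mapsto\omega^\lambda$ gives $\widehat M(\lambda b)=\eta(\lambda)^n\widehat M(b)$, whence $M(\lambda x)=\eta(\lambda)^nM(x)$. Interchanging $x$ and $y$ completes the proof. \hfill$\square$

\section{Proof of Theorem~\ref{main}}\label{sec:main}

\subsection{Preliminaries}

Fix $n$, and suppose that for infinitely many primes $p$ there is a pseudo-oval $\cO$ of $\PG(3n-1,p)$ that is not a pseudo-conic. Fix a non-principal ultrafilter on these primes. All our objects depend on $p$, and all assertions are made for almost all $p$ in the sense of the ultrafilter. Limits and the symbols $O,o$ refer to it too, and $\kappa$ denotes a positive constant that may change from line to line. An estimate proved for an arbitrary choice of one object for each $p$ is uniform in that choice.

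A polynomial is {\em bounded} if its degree is, and a variety is {\em bounded} if it is defined by bounded polynomials. {\em Irreducible} means irreducible over $\Fb$, and {\em rational} means defined over $\Fp$. Bounded objects have limits over the ultraproduct $K$ of the fields $\Fb$. This is an algebraically closed field of characteristic zero, on which Frobenius acts. Dimension, irreducibility and ideal membership pass to and from the limit \cite{vdDS}. A constructible condition that holds at the {\em generic} point of the limit holds outside a bounded proper subvariety.

Let $W$ be a bounded irreducible rational variety of dimension $r$. By the Lang--Weil theorem \cite{LW}, it has $(1+o(1))p^r$ rational points. If a polynomial $G$ does not vanish on $W$, then it has $O(p^{r-1}\deg G)$ rational zeros on $W$, where a zero at a smooth point may be counted with its order. This is B\'ezout's theorem for the divisor of $G$ and $r-1$ general combinations of the $x_i^p-x_i$. We call it the {\em zero bound}.

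If $q$ is a power of $p$ and $I$ is an ideal, then $I^{[q]}$ is the ideal generated by the $q$th powers of the elements of $I$. In a regular local ring of dimension $r$ with maximal ideal $\fm$, every element of order greater than $r(q-1)$ lies in $\fm^{[q]}$. We write $x^p$ for $(x_1^p,\dots,x_N^p)$. At a rational point $z$ we have
\begin{equation}\label{eq:frob}
G(x,x^p)\equiv G(x,z)\pmod{\fm_z^{[p]}}
\end{equation}
for every polynomial $G(x,y)$.

\begin{lemma}\label{lem:root}
Let $g_1,\dots,g_c,B\in\Fp[x_1,\dots,x_N]$, and let $q$ be a power of $p$. There are rational polynomials $B_\alpha$ of degree at most $(\deg B)/q+\sum_i\deg g_i$ with the following property. Let $z$ be a rational point of the scheme $g=0$ at which the $dg_i$ are independent, and let $j\geq1$. In the local ring of this scheme at $z$, all the $B_\alpha$ lie in $\fm_z^j$ if and only if $B\in(\fm_z^j)^{[q]}$.
\end{lemma}

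\begin{proof}
Write $(g_1\cdots g_c)^{q-1}B=\sum_\alpha B_\alpha^q\,x^\alpha$, where $0\le\alpha_i<q$. The ambient local ring at $z$ is free on the $x^\alpha$ over its subring of $q$th powers. So all the $B_\alpha$ lie in an ideal $I$ of that ring if and only if the left side lies in $I^{[q]}$. Complete the $g_i$ to local coordinates $g,t$, and take $I=(g)+(t)^j$.
\end{proof}

For a non-zero power series $f$ without constant term, let $\nu(f)$ be the largest $k$ with $f^k\notin\fm^{[p]}$. We use the following form of a theorem of Hara and Yoshida \cite[Theorem 6.8]{HY}, see also \cite{MTW}. {\em If $f$ is a bounded polynomial with $f(0)=0$ and with non-zero limit $f_K$, then $\lim\nu(f)/p$ is the log canonical threshold $\lct(f_K)$ at the origin.} To obtain this form, apply their comparison of test ideals and multiplier ideals over the ring generated by the coefficients of $f_K$, and recall that the $F$-pure threshold of $f$ lies between $\nu(f)/p$ and $(\nu(f)+1)/p$.

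\begin{lemma}\label{lem:convex}
Let $r,l$ be fixed, and let $f_1,\dots,f_l\in\Fb[[t_1,\dots,t_r]]$ be non-units. If the products $f^\alpha$ and $f^{\alpha'}$ lie outside $\fm^{[p]}$, then so does $f^\beta$ for some $\beta$ with $\beta_i\ge(\alpha_i+\alpha_i')/2-o(p)$ for all $i$.
\end{lemma}

\begin{proof}
It is enough to prove this with error $O(\varepsilon p)$ for each fixed $\varepsilon>0$. Write $f_i=\tilde f_i+h_i$, where $\deg\tilde f_i<M$, $h_i\in\fm^M$ and $M>r/\varepsilon$ is fixed. If $f^\alpha\notin\fm^{[p]}$, then some term $\tilde f^{\alpha-\gamma}h^\gamma$ of its expansion lies outside $\fm^{[p]}$, and so $|\gamma|\le\varepsilon p$. The same holds with $f$ and $\tilde f$ interchanged. So we may assume that the $f_i$ are bounded polynomials.

Fix an integer $Q>1/\varepsilon$. Choose fixed integer vectors $e,e'\geq0$, within $O(1)$ of $Q\alpha/p$ and $Q\alpha'/p$, such that $\lceil p/Q\rceil e\le\alpha$ and $\lceil p/Q\rceil e'\le\alpha'$. The theorem quoted above shows that $f_K^e$ and $f_K^{e'}$ have threshold at least $1/Q$. On a common log resolution we see that $f_K^{e+e'}$ has threshold at least $1/(2Q)$. The same theorem now gives $\nu(f^{e+e'})\ge p/(2Q)-o(p)$.
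\end{proof}

\subsection{Finding a variety in a pointset}

For a set $A$ and a polynomial $P$, write $A_P=\{z\in A:P(z)\ne0\}$.

\begin{theorem}\label{thm:leaf}
Let $N$ and $\varepsilon>0$ be fixed, and let $A\subseteq\Fp^N$ be non-empty. There are a bounded irreducible rational variety $\cX$ and a rational polynomial $P$ of degree at most $\varepsilon p$ such that $A_P\subseteq\cX$ and $|A_P|\ge\kappa p^{\dim\cX}$. Here $\kappa$ depends only on $N$ and $\varepsilon$.
\end{theorem}

\begin{proof}
A {\em frame} of length $c$ and level $\delta$ is a list $(P;g_1,\dots,g_c)$ of rational polynomials of degree at most $\delta p$ such that $A_P\ne\emptyset$ and, at each point of $A_P$, the $g_i$ vanish and have independent differentials. There is a frame of length $0$ at every level, and there is none of length $N+1$. So it suffices to prove the following. For each $\delta'\in(0,\varepsilon]$ there is $\delta>0$ such that a frame of length $c$ and level $\delta$ yields either the theorem or a frame of length $c+1$ and level $\delta'$.

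Put $r=N-c$ and $\theta=\delta'/(4N+4)$. Choose $b$ so large that $k=\lceil(b+1)/\theta\rceil$ satisfies
\begin{equation}\label{eq:b}
\binom{k-1+r}{r}<\binom{b+r+1}{r+1}.
\end{equation}
Call a polynomial {\em small} if its degree is at most $\delta p$ times a constant depending only on $N,\theta,b$. We choose $\delta$ last, so that the small polynomials below have degree at most $\theta p/2$.

Multiply $P$ by a Jacobian minor that is non-zero at some point of $A_P$. Cramer's rule then gives $r$ derivations with small coefficients that kill the $g_i$ and span the tangent space of $g=0$ at each point of $A_P$. Let $M_j(x)$ be the matrix obtained by applying the words of length less than $j$ in these derivations to the monomials of degree at most $b$. Orders of vanishing are taken on $g=0$. Thus the kernel of $M_j(z)$ consists of the polynomials of degree at most $b$ and order at least $j$ at $z$. Let $\Delta$ be a largest minor of $M_k$ that is non-zero at some point of $A_P$, and multiply $P$ by $\Delta$. Let $W$ be the union of the components of $g=0$ that meet $A_P$.

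If a rational polynomial of degree at most $\delta'p/2$ vanishes on $A_P$ and has order exactly $1$ at one of its points, then it extends the frame, after $P$ is multiplied by one more minor. So suppose there is no such polynomial. We claim:
\begin{itemize}
\item[$(*)$] A rational polynomial $G$ of degree at most $\theta\mu p$ with order at least $\mu\ge1$ at every point of $A_P$ vanishes on $W$.
\end{itemize}
If not, we may take $\mu$ to be the least order of $G$ on $A_P$. Let $q>\mu$ be a power of $p$, and let $B=G^{\lceil rq/\mu\rceil}$. Then $B\in\fm_z^{[q]}$ for all $z\in A_P$, while $B$ has order less than $(r+1)q$ at some point. By Lemma~\ref{lem:root}, some $B_\alpha$ vanishes on $A_P$ and has order at most $r$ at some point. Its degree is at most $(r+1)\theta p+c\delta p$. Applying fewer than $r$ derivations gives a polynomial of the excluded kind. (For $r=0$ the claim is trivial.) This proves $(*)$.

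Next we bound the degrees of the components of $W$. Let $I$ be the set of columns of $\Delta$. For each column $\alpha\notin I$, Cramer's rule gives a polynomial
\[
G(x,y)=\Delta(x)y^\alpha+\sum_{\beta\in I}c_\beta(x)y^\beta
\]
with small coefficients such that $G(z,\cdot)$ lies in the kernel of $M_k(z)$ for all $z\in A_P$. By $(*)$ the same holds at every point of $W$. So $G$ has order at least $k$ along the diagonal of $W\times W$. By (\ref{eq:frob}), $G(x,x^p)$ has order at least $k$ on $A_P$. Its degree is at most $(b+1)p\le\theta kp$, so it vanishes on $W$. Hence the terms of order $k$ along the diagonal vanish at the points of $A_P$. That is, $G(z,\cdot)$ lies in the kernel of $M_{k+1}(z)$ for $z\in A_P$. By $(*)$ again, $G$ has order at least $k+1$ along the diagonal.

Apply one of the derivations, in the variable $x$, to $G/\Delta$. The result lies in the kernel of $M_k(x)$ and is supported on the independent columns $I$, so it is zero. Thus each $c_\beta/\Delta$ is locally a power series in $p$th powers. So $\prod_{\lambda\in\Fp}(c_\beta-\lambda\Delta)$ has order at least $p$ on $A_P$, and by $(*)$ it vanishes on $W$. Therefore $c_\beta/\Delta$ is constant on each component.

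Fix $z\in A_P$, and let $\cX$ be the component through $z$. It is rational, as $z$ is a smooth rational point. Since $G(x,x)=0$ on $W$, each polynomial $G(z,\cdot)$ vanishes on $\cX$. So the polynomials of degree at most $b$ span a space of functions on $\cX$ of dimension at most $|I|\le\binom{k-1+r}{r}$. If $\deg\cX>b$, then a general projection of $\cX$ is a hypersurface of degree greater than $b$ in $(r+1)$-space, contradicting (\ref{eq:b}). Hence $\deg\cX\le b$.

It remains to remove the other components. Choose bounded rational $h_1,\dots,h_c$ in the ideal of $\cX$, with independent differentials at $z$. Choose a bounded rational $Q$, with $Q(z)\ne0$, that multiplies this ideal into $(h_1,\dots,h_c)$. Division by a bounded Gr\"obner basis for a graded order gives $Qg_i=\sum_ja_{ij}h_j$ with small $a_{ij}$. Put $P_1=Q\det(a_{ij})$. Then $P_1(z)\ne0$, and $A_{PP_1}\subseteq\cX$. If $G$ has degree at most $\theta p/2$ and vanishes on $A_{PP_1}$, then $(*)$ applied to $GP_1$ shows that $G$ vanishes on $\cX$. So $|A_{PP_1}|\ge\binom{\lfloor\theta p/2\rfloor+r}{r}$, as required.
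\end{proof}

\subsection{Isolating a point of a slice}

Let $C$ be a slice, and identify the coset $v+T_i$ containing it with affine $2n$-space.

\begin{defn}\label{def:piece}
A {\em piece} of $C$ of dimension $r$ and {\em cost} $\varepsilon$ consists of a bounded irreducible rational variety $W$ of dimension $r$, bounded rational polynomials $g_1,\dots,g_{2n-r}$ vanishing on $W$, and a set $S\subseteq C\cap W$ of at least $\kappa p^r$ points, satisfying the following conditions.
\begin{itemize}
\item[(P1)] $S=C_{P}$ for a rational polynomial $P$ of degree at most $(\varepsilon+o(1))p$.
\item[(P2)] The $dg_j$ are independent at every point of $S$.
\item[(P3)] For each $z\in S$, there are fewer than $p/2$ rational points $x\in W$ at which the $dg_j$ are independent and $dg_j(x)(z-x)=0$ for all $j$.
\end{itemize}
\end{defn}

Multiplying $P$ by a bounded polynomial lets us remove any bounded proper subvariety of $W$ from $S$, at no cost. Fix a piece. All local rings below are those of $W$. Put
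\[
\rho_j(x,y)=dg_j(x)(y-x),\qquad R_j(x)=\rho_j(x,x^p),
\]
and let $\fa_z$ be the ideal generated by the $\rho_j(x,z)$ at $z\in S$. By Taylor's formula, $\rho_j$ has order at least $2$ along the diagonal of $W\times W$, so $\fa_z\subseteq\fm_z^2$. Note that $\deg R_j\le p+O(1)$. Modulo $\fm_z^{[p]}$, the $R_j$ generate $\fa_z$ and the $x_i^p-x_i$ generate $\fm_z$.

\begin{lemma}\label{lem:isolate}
Let $B$ be a rational polynomial such that $\fm_zB\subseteq\fm_z^{[p]}$ for all $z\in S$, and $B\notin\fm_{z_0}^{[p]}$ for some $z_0\in S$. Then $(\deg B)/p\ge m-\varepsilon p-o(p)$.
\end{lemma}

\begin{proof}
Let $\iota_{z_0}$ be the polynomial of degree $2n(p-1)$ that is $1$ at $z_0$ and $0$ at all other rational points. Lemma~\ref{lem:root}, applied to $\iota_{z_0}B$ with $q=p$ and $j=1$, gives a polynomial of degree at most $(\deg B)/p+O(1)$ that vanishes on $S\setminus\{z_0\}$ but not at $z_0$. Its product with $P$ has non-zero sum over $C$. Now use Lemma~\ref{lem:comb}(3).
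\end{proof}

\begin{theorem}\label{thm:key}
Let $G$ be a rational polynomial of degree $O(p)$, and let $\beta=O(p)$. Suppose that $G$ vanishes on $S$, and that $G^\beta\notin\fm_z^{[p]}$ for some $z\in S$. (We allow $G=0$, $\beta=0$, with $G^0=1$.) Then there are $z_0\in S$ and integers $a$ and $\beta'=\beta-o(p)$ such that
\[
\fa_{z_0}^a\,G^{\beta'}\not\subseteq\fm_{z_0}^{[p]}\qquad\mbox{and}\qquad a+\beta(\deg G)/p\ge m-\varepsilon p-o(p).
\]
\end{theorem}

\begin{proof}
For $0\le b\le\beta$, let $a(b)$ be the largest $a$ such that $\fa_z^aG^b\not\subseteq\fm_z^{[p]}$ for some $z\in S$. This is non-increasing in $b$. Let $\beta'=\max(0,\beta-\lfloor p/j\rfloor)$, where $j$ tends to infinity with $p$. If it does so slowly enough, then
\begin{equation}\label{eq:max}
a(b)\le a(\beta')+o(p)\quad\mbox{whenever }b\ge\beta-o(p).
\end{equation}
Put $a=a(\beta')$. Let $c$ be the largest integer such that $\fm_z^c\fa_z^aG^{\beta'}\not\subseteq\fm_z^{[p]}$ for some $z\in S$, and let $z_0$ be such a point. Then Lemma~\ref{lem:isolate} applies to a suitable product $B=R^\alpha(x^p-x)^\gamma G^{\beta'}$ with $|\alpha|=a$ and $|\gamma|=c$. So it suffices to show that $c=o(p)$.

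Work at $z_0$, over $\Fb$, and write $\rho_j$ for $\rho_j(x,z_0)$. Call $h\in K[x]$ {\em addable} if there are exponents with
\[
\rho^\alpha G^bh^e\notin\fm^{[p]},\qquad|\alpha|\ge a-o(p),\quad b\ge\beta-o(p),\quad e\ge\kappa p .
\]
Let $\fp$ be the set of polynomials that are not addable. By the binomial theorem, $\fp$ is an ideal. It contains the ideal of $W$, and every $h$ with $h(z_0)\ne0$ is addable. By Lemma~\ref{lem:convex}, a product of two addable polynomials is addable, so $\fp$ is prime. It is invariant under Frobenius, since $W,z_0,\rho_j,G$ are rational. By (\ref{eq:max}) it contains every $\rho_j$.

Thus $\fp$ defines a bounded irreducible rational subvariety of $W$ through $z_0$ on which the $\rho_j$ vanish. By (P3) and the Lang--Weil theorem, this subvariety is the point $z_0$. So no coordinate function centred at $z_0$ is addable, and hence $c=o(p)$.
\end{proof}

\begin{corollary}\label{cor:eff}
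\begin{enumerate}
\item A piece of cost $\varepsilon$ has dimension at least $n-2\varepsilon$.
\item Consider a piece of dimension $n$ and cost $0$, and fix $\mu\ge1$. If a rational polynomial $G$ does not vanish on $W$ and has order at least $\mu$ at every point of $S$, then $\deg G\ge(\mu/2-o(1))p$.
\end{enumerate}
\end{corollary}

\begin{proof}
For part 1 take $\beta=0$ in Theorem~\ref{thm:key}, and note that $2a\le r(p-1)$. For part 2 we may assume $\deg G=O(p)$. By the zero bound, $G$ has bounded order $\mu'$ at some point of $S$. Take $\beta=\lfloor p/(\mu'+1)\rfloor$ in Theorem~\ref{thm:key}, and note that $2a+\mu\beta'\le n(p-1)=2m$.
\end{proof}

\subsection{$\Omega$ lies on varieties of dimension $2n$}

We now construct pieces. To obtain (P3), we use all $s+1$ tangent spaces at once.

\begin{lemma}\label{lem:pieces}
Let $\cX\subseteq V$ be a bounded irreducible rational variety of dimension $d$. Let $P$ be a rational polynomial of degree at most $(\varepsilon+o(1))p$, where $\varepsilon\le1/4$, such that $\Omega_P\subseteq\cX$ and $|\Omega_P|\ge\kappa p^d$. Then every $X_k$ that meets $\Omega_P$ lies in $\cX$. Further, a proportion at least $1-2\varepsilon-o(1)$ of the slices have a piece of dimension $d-n$ and cost $\varepsilon$, with $S\subseteq\Omega_P$ and with $W$ a component of $\cX\cap(v+T_i)$.
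\end{lemma}

\begin{proof}
If $P$ does not vanish on $X_k$, then it is non-zero at $(1-\varepsilon-o(1))s$ or more of its vectors. So $X_k\subseteq\cX$. As $|\Omega|=s^2$, we have $n\le d\le2n$. Put $r=d-n$.

Choose bounded rational $g_1,\dots,g_{3n-d}$ vanishing on $\cX$, with generically independent differentials. After multiplying $P$ by a Jacobian minor, we may assume they are independent on $\Omega_P$. Let $J$ be the set of $k$ such that $X_k$ meets $\Omega_P$, so $|J|\ge\kappa p^r$. If $z\in\Omega_P\cap X_k$ and $i\ne k$, then $T_z\cX+T_i=V$, since $T_z\cX\supseteq X_k$. So the $dg_j(z)$ remain independent on $T_i$, and $\cX\cap(z+T_i)$ is smooth of dimension $r$ at $z$.

A slice has at most $|J|$ points in $\Omega_P$, and the average is at least $(1-\varepsilon-o(1))|J|$. So a proportion at least $1-2\varepsilon-o(1)$ of the slices have $|J|/2$ or more.

Count the triples $(x,z,i)$ in which $x$ is a rational point of $\cX$ with independent $dg_j(x)$, and
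\[
z\in\Omega\cap(x+T_x\cX),\qquad 0\ne z-x\in T_i .
\]
By Lemma~\ref{lem:comb}(1,2), each $x$ gives at most $4s$ triples. Call $(z,i)$ {\em bad} if it lies in at least $p/2-1$ triples. There are $O(sp^{d-1})$ bad pairs, which is $O(p^{r-1})$ per slice on average. So all but $o(s^2)$ slices have at most $p^{r-1/2}$ bad points.

Take a slice with both properties, and a component $W$ of $\cX\cap(v+T_i)$ that contains at least $\kappa p^r$ points of $\Omega_P$. Counting dimensions gives a rational polynomial of degree $o(p)$ that vanishes at the bad points and on the other components, but not on $W$. Multiply $P$ by it. By the zero bound this removes only $o(p^r)$ points of $W$, and what remains is a piece.
\end{proof}

\begin{theorem}\label{thm:cover}
The set $\Omega$ is contained in a union of boundedly many bounded irreducible rational varieties of dimension $2n$, each containing at least $\kappa s^2$ of its points.
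\end{theorem}

\begin{proof}
Suppose that some such varieties have been found, and that the set $A$ of points of $\Omega$ outside them is non-empty. Theorem~\ref{thm:leaf} with $\varepsilon=1/4$ gives $\cX$ and $P$. Some bounded rational polynomial vanishes on the varieties already found and is non-zero on a positive proportion of $A_P$. Lemma~\ref{lem:pieces} applies to its product with $P$, and Corollary~\ref{cor:eff}(1) gives $\dim\cX=2n$. So $\cX$ contains at least $\kappa s^2$ new points, where $\kappa$ depends only on $n$. The process stops after at most $1/\kappa$ steps.
\end{proof}

\subsection{$\Omega$ fills a single variety}

Let $\cX$ be one of the varieties in Theorem~\ref{thm:cover}. Let $P$ be a bounded rational polynomial that vanishes on the others but not on $\cX$. By Lemma~\ref{lem:pieces}, all but $o(s^2)$ slices have a piece of dimension $n$ and cost $0$ lying in $\cX$. We call these slices {\em typical}.

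For such a piece, let $\II_z$ be the map on $T_zW$ whose $n$ components are the quadratic terms of the $\rho_j(x,z)$. Up to a scalar, it is the second fundamental form of $W$ at $z$.

\begin{theorem}\label{thm:dense}
In a typical slice, $\II_z$ is dominant for generic $z\in W$, and $|S|=(1+o(1))s$. Consequently, $\cX$ contains all but $o(s)$ elements of $\cO$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:comb}(3), $S-S$ has at least $\kappa p^{2n}$ elements. So the difference map on $W\times W$ is dominant. As $K$ has characteristic zero, the tangent spaces at two generic points of $W$ meet trivially. Hence $y\mapsto\rho(x,y)$ is dominant on $W$ for generic $x$.

Suppose that $\II_x$ is not dominant. Then $\Phi_x(\II_x)=0$ for a non-zero form $\Phi_x$, of degree $e$ say, whose coefficients are bounded rational polynomials in $x$. The polynomial $G(x,y)=\Phi_x(\rho(x,y))$ does not vanish on $W\times W$, and has order at least $2e+1$ along the diagonal. By (\ref{eq:frob}), $G(x,x^p)$ has order at least $2e+1$ on $S$, and has bounded order at most points of $S$. Its degree is at most $ep+O(1)$. This contradicts Corollary~\ref{cor:eff}(2).

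Now work at the generic point of $W$, over its field of definition $F$, with local coordinates $t$. The components of $\II$ generate a polynomial ring $\Lambda$. For each $i\ge0$, the $\Lambda$-module $\bigoplus_kF[t]_{2k+i}$ is torsion-free, and its rank $D$ is finite and independent of $i$. For $i\ge i_0$, say, the forms of degree $i$ generate a submodule of rank $D$. Put $N_k=Dk^{n-1}/(n-1)!$. For fixed $i$ and $k\to\infty$ we have the following estimates.
\begin{itemize}
\item[(a)] The terms of degree $2k+i$ of the elements of $\fa^k\cap\fm^{2k+i}$ form a space of dimension at most $N_k+O(k^{n-2})$.
\item[(b)] If $i\ge i_0$, the products of $k$ components of $\II$ with forms of degree $i$ span a space of dimension $N_k+O(k^{n-2})$.
\end{itemize}
Indeed, in each case the direct sum over $k$ is a finitely generated submodule of the module above. In (a) this is because it is a subquotient of the Rees algebra $\bigoplus_k\fa^k$ that is killed by $\fm$.

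Suppose that $|S|\le(1-\kappa)s$. Fix a large integer $j$, and then a large integer $k$. Remove a bounded proper subvariety from $W$ and $S$, so that the finitely many dimensions used below take their generic values. Let $E$ be the $\Fp$-subspace of the coordinate ring of $W$ spanned by the products $R^\alpha Q$ with $|\alpha|=k$ and $\deg Q\le(j-1)p/2$. By (a), having order at least $2k+j$ on $S$ imposes at most
\[
|S|\,j\,\bigl(N_k+O(k^{n-2})\bigr)
\]
linear conditions on $E$.

On the other hand, let $z$ be any remaining rational point of $W$. Write $i\geq i_0$ as $2e+i'$ with $i'\in\{i_0,i_0+1\}$, and consider the polynomials
\[
\iota_zR^\alpha(x^p-x)^\gamma,\qquad|\alpha|=k+e,\quad|\gamma|=i' .
\]
They lie in $E$ if $i\le j-c_0$, where $c_0$ depends only on $n$ and $i_0$. They have order greater than $2k+i$ at the other remaining rational points. By (b), their terms of degree $2k+i$ at $z$ span a space of dimension $N_k+O(k^{n-2})$. Letting $z$ and $i$ vary, we get a triangular system, and so
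\[
\dim E\ge(1-o(1))\,s\,(j-c_0-i_0)\bigl(N_k+O(k^{n-2})\bigr).
\]
For $j$ and $k$ large, this exceeds the number of conditions. So some non-zero $G\in E$ has order at least $2k+j$ on $S$. As $\deg G\le(2k+j-1)p/2+O(1)$, this contradicts Corollary~\ref{cor:eff}(2).

Thus $|S|=(1+o(1))s$. The points of $S$ lie in distinct elements of $\cO$, and these elements lie in $\cX$ by Lemma~\ref{lem:pieces}.
\end{proof}

\subsection{The $T_k$ are tangent to $\cX$}

\begin{theorem}\label{thm:contact}
For all but $o(s^2)$ vectors $x\in\Omega$ we have $T_x\cX=T_k$, where $x\in X_k$.
\end{theorem}

\begin{proof}
Take a typical slice $C\subset v+T_i$. By Theorem~\ref{thm:dense}, $C$ and the set of rational points of $W$ differ in $o(s)$ points. We first show that $\chi(x+w)=1$ for all but $o(s^2)$ rational pairs $(x,w)$ with $x\in W$ smooth and $w\in T_xW$.

We may assume that the $dg_j(x)$ are independent, that the derivative of $\II_x$ at $w$ is invertible, and that $z=x+w\notin W$. Consider the following polynomial equations in $(x',u)$, where $e=1-u^2$:
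\[
g(x')=0,\qquad \frac{g(x'+e(z-x'))-g(x')}{e}=0 .
\]
They hold at $(x,1)$. There the Jacobian with respect to $x'$ is invertible, by the assumption on $\II_x$. So the component through $(x,1)$ is a bounded irreducible rational curve on which $u$ is not constant. It has $(1+o(1))p$ rational points. Each of these with $u\ne0,\pm1$ gives rational points $x'$ and $y'=x'+e(z-x')$ of $W$ with
\[
z=(1-e^{-1})x'+e^{-1}y' .
\]
A triple $(x',y',e)$ determines $z$, so it arises from boundedly many of our pairs $(x,w)$. Only $o(s^2p)$ triples have $x'\notin C$ or $y'\notin C$. So all but $o(s^2)$ pairs give a triple with $x',y'\in C$. Then $x'\ne y'$, and $x'-y'\in T_i\setminus X_i$, so $\chi(x'-y')=1$. Lemma~\ref{lem:comb}(4) now gives
\[
\chi(z)=\eta\bigl(-(1-e^{-1})e^{-1}\bigr)^n=\eta(u^2/e^2)^n=1,
\]
as claimed.

Suppose the theorem is false. Then there are at least $\kappa s^2$ smooth points $x$ of $\cX$ with $x\in X_k\subseteq\cX$ and $T_x\cX\ne T_k$ for some $k$. For such a point, $T_x\cX$ contains at least $s-s/p$ cosets of $X_k$ outside $T_k$. By Lemma~\ref{lem:comb}(4), each coset contains at least $(s-3)/4$ vectors $w$ with $\chi(w)=1$ and $\chi(x+w)=-1$. Each such $w$ lies in some $T_i$ with $i\ne k$. This gives at least $\kappa s^4$ triples $(i,x,w)$ with $w\in T_x\cX\cap T_i$ and $\chi(x+w)=-1$. But each slice accounts for at most $s^2$ of these triples, and each typical slice accounts for $o(s^2)$. So there are only $o(s^4)$, a contradiction.
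\end{proof}

\subsection{$\cX$ is a join of $n$ plane curves}

We now pass to the limit over $K$. The variety $\cX$ is a cone, as it contains a dense set of subspaces $X_k$. By Theorem~\ref{thm:contact}, the image of its Gauss map $x\mapsto T_x\cX$ contains almost all the $T_k$, so it has dimension at least $n$. The fibres over these points have dimension at least $n$ and are dense in $\cX$. So the image has dimension exactly $n$. In characteristic zero, the closure of a general fibre of the Gauss map is a linear space \cite{zak}.

Thus there is a smooth irreducible variety $Z$ of dimension $n$, whose points $u$ are flags $X(u)\subset T(u)$ of dimensions $n$ and $2n$, with the following properties. The $X(u)$ sweep out a dense subset of $\cX$, the space $T(u)$ is tangent to $\cX$ along $X(u)$, and all but $o(s)$ of the flags $(X_k,T_k)$ lie in $Z$. Everything proved so far applies equally to $\cO^*$. The two families share almost all their rational points, so the family for $\cO^*$ consists generically of the dual flags $T(u)^\perp\subset X(u)^\perp$.

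Take $u$ generic, and write $X,T$ for $X(u),T(u)$. For $\tau\in T_uZ$, differentiating the flag gives linear maps
\[
\varphi(\tau):X\to T/X,\qquad\psi(\tau):T/X\to V/T .
\]
For a local section $x(u)\in X(u)$, the second derivative $\partial_\tau\partial_{\tau'}x$ is $\psi(\tau)\varphi(\tau')x$ modulo $T$. So $\psi(\tau)\varphi(\tau')=\psi(\tau')\varphi(\tau)$. In a typical slice, $u\mapsto X(u)\cap(v+T_i)$ parametrises $W$ birationally. Up to a linear change of coordinates, $\II_x$ is the map $\tau\mapsto\psi(\tau)\varphi(\tau)x$.

By Theorem~\ref{thm:dense}, this map is dominant for generic $x$. So, for generic $\tau_0$, the maps $\psi(\tau_0)$ and $\tau\mapsto\varphi(\tau)x$ are bijective. Dually, $\varphi(\tau_0)$ is bijective. Use $\varphi(\tau_0)$ and $\psi(\tau_0)$ to identify $X$, $T/X$ and $V/T$. Then $\psi=\varphi$, and the $\varphi(\tau)$ form a commuting space $\cA$ of dimension $n$ that contains the identity and has a cyclic vector $x$. The algebra it generates has dimension $n$, so $\cA$ is itself an algebra. We identify $T_uZ$ with $\cA$, so that
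\[
\II_x(\tau)=\tau^2x .
\]

Let $\sigma_1,\dots,\sigma_j$ be the algebra homomorphisms from $\cA$ to the base field. For each such $\sigma$ there is a covector $\xi_\sigma(u)\in T^\perp$, unique up to a scalar, with $\xi_\sigma(\tau x)=\sigma(\tau)\xi_\sigma(x)$. These are exactly the covectors $\xi\in T^\perp$ for which the quadratic form $\xi\circ\II_x$ has rank one. So their directions do not depend on $\tau_0$, and they form a Galois-invariant set.

In a typical slice, put $\rho_\sigma(x,y)=\xi_\sigma(u)(y)$, where $x\in X(u)\cap W$. Scale the $\xi_\sigma$ so that the elementary symmetric functions of the $\rho_\sigma$ are bounded rational polynomials. Remove a bounded proper subvariety from $S$. At each $z\in S$, the $\rho_\sigma(x,z)$ are then power series in $\fa_z$ of the form
\begin{equation}\label{eq:rankone}
\rho_\sigma(x,z)=c_\sigma t_\sigma^2+\mbox{terms of order at least $3$},\qquad c_\sigma\ne0,
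\end{equation}
where the $t_\sigma$ are independent local coordinates with linear parts $\sigma$.

\begin{lemma}\label{lem:etale}
The algebra $\cA$ has no non-zero nilpotent element. That is, $j=n$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:key} to $G=\prod_\sigma\rho_\sigma(x,x^p)$ and $\beta=(p-1)/2$. This is allowed, since $G^\beta$ has leading term a multiple of $\prod_\sigma t_\sigma^{p-1}$. As $\deg G\le jp+O(1)$, we get $\fa^aG^{\beta'}\not\subseteq\fm^{[p]}$ at some point of $S$, with $a\ge(n-j)p/2-o(p)$ and $\beta'=p/2-o(p)$.

If $\cA$ has a non-zero radical, choose $e\ne0$ in the radical and annihilated by it. Complete the $t_\sigma$ to local coordinates in such a way that only one of them, $t_0$ say, has non-zero derivative along $e$. In $\tau^2$, the coordinate $t_0$ occurs only in products $t_0t_\sigma$. Give weight $6/5$ to each $t_\sigma$, weight $4/5$ to $t_0$, and weight $1$ to the others. Every monomial of degree at least $3$ has weight at least $12/5$. So $\fa$ has weight at least $2$, and each $\rho_\sigma$ has weight at least $12/5$. A monomial outside $\fm^{[p]}$ has weight at most $(n+(j-1)/5)p$. Hence
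\[
\Bigl(n+\frac{j}{5}\Bigr)p-o(p)\le2a+\frac{12}{5}j\beta'\le\Bigl(n+\frac{j-1}{5}\Bigr)p,
\]
which is false.
\end{proof}

\begin{lemma}\label{lem:square}
For generic $u'\in Z$ and generic $z\in X(u')$, each function $u\mapsto\xi_\sigma(u)(z)$ is a square in the ring of formal power series at $u'$.
\end{lemma}

\begin{proof}
Suppose not, and choose a typical slice in which this fails at some $z_1\in S$. Completing the square in (\ref{eq:rankone}) gives $\rho_\sigma(x,z_1)=t^2+g$ for some $\sigma$. Here $t$ has linear part a multiple of $t_\sigma$, and $g$ is a non-zero series in the other coordinates. We may choose the slice and $z_1$ so that $g$ has bounded order $e\ge3$. Fix a small $\theta>0$, and put
\[
a=\lfloor\theta p\rfloor,\qquad\beta=(p-1)/2+a,\qquad B=\sum_{\sigma'}\rho_{\sigma'}(x,x^p)^\beta .
\]
As a power sum, $B$ is a rational polynomial of degree at most $\beta p+O(p)$.

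At any point of $S$, a term of $\rho_{\sigma'}^\beta$ outside $\fm^{[p]}$ uses at most $(p-1)/2$ factors $t_{\sigma'}^2$. So $B$ has order at least $2\beta+a$ modulo $\fm^{[p]}$. At $z_1$, the lowest term of $\rho_\sigma^\beta$ modulo $\fm^{[p]}$ is that of $\binom\beta at^{p-1}g^a$. It is non-zero since $ea<p$, and it has degree at most $ea$ in the other coordinates. For $\sigma'\ne\sigma$, the terms of $\rho_{\sigma'}^\beta$ of the same total degree have degree at least $p-1-2ea>ea$ in $t_{\sigma'}$. So there is no cancellation, and $B\notin\fm_{z_1}^{[p]}$.

Let $\mu\ge2\beta+a$ be the least order of $B$ modulo $\fm_z^{[p]}$ for $z\in S$, attained at $z_0$. Some monomial of degree $n(p-1)-\mu$ multiplies the leading form of $B$ at $z_0$ to a non-zero multiple of $\prod_\sigma t_\sigma^{p-1}$. This monomial is a product of squares $t_\sigma^2$ and at most $n$ linear factors, and each $t_\sigma^2$ is a leading form of an element of $\fa_{z_0}$. So there is a product $B'=BR^\alpha(x^p-x)^\gamma$ outside $\fm_{z_0}^{[p]}$, with $2|\alpha|+|\gamma|=n(p-1)-\mu$ and $|\gamma|\le n$. It has order at least $n(p-1)$ modulo $\fm_z^{[p]}$ at every $z\in S$. But $(\deg B')/p\le m-a/2+O(1)$, contradicting Lemma~\ref{lem:isolate}.
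\end{proof}

\begin{theorem}\label{thm:join}
There is a decomposition $V\otimes K=V_1\oplus\dots\oplus V_n$ into subspaces of dimension $3$ such that every $X(u)$ is spanned by one vector from each $V_i$.
\end{theorem}

\begin{proof}
Consider $f(u,z)=\xi_\sigma(u)(z)$ on $Z\times\cX$, near a generic point with $z\in X(u)$. Complete the square with $z$ as a parameter. By Lemma~\ref{lem:square} there is no remainder, so $f$ is the square of a local coordinate. Fixing $u$, we see that the hyperplane $\xi_\sigma(u)$ is tangent to $\cX$ along a hypersurface. So $\xi_\sigma(u)\in T(u')^\perp$ for all $u'$ in a hypersurface $H$ of $Z$ through $u$, whose tangent space at $u$ is $\ker\sigma$.

At $u'\in H$, differentiating along $H$ shows that $\xi_\sigma(u)\circ\psi(\tau)=0$ for $\tau\in T_{u'}H$. So $\xi_\sigma(u)$ gives a quadratic form of rank one at $u'$, and by continuity it is proportional to $\xi_\sigma(u')$. Hence the differential of the projective map $u\mapsto[\xi_\sigma(u)]$ kills $\ker\sigma$. It is not zero, since $\xi_\sigma\circ\psi\ne0$.

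The $n$ forms $\sigma$ are independent. So there are local coordinates $(u_\sigma)$ on $Z$, with $du_\sigma$ proportional to $\sigma$, such that $\xi_\sigma$ can be scaled to depend only on $u_\sigma$. Let $x_\sigma(u)\in X(u)$ be the common eigenvectors of $\cA$. They span $X(u)$, and they play the role of the $\xi_\sigma$ for $\cO^*$. So, by duality, $x_\sigma$ can also be scaled to depend only on $u_\sigma$.

For $\sigma\ne\sigma'$, the identity $\xi_\sigma(u_\sigma)\bigl(x_{\sigma'}(u_{\sigma'})\bigr)=0$ holds in two independent variables. So every derivative of $\xi_\sigma$ kills the span $V_{\sigma'}$ of the curve $x_{\sigma'}$. Also
\[
\xi_\sigma(x_\sigma)=\xi_\sigma(x_\sigma')=0,\qquad\xi_\sigma(x_\sigma'')\ne0 .
\]
Hence the pairing between $\xi_\sigma,\xi_\sigma',\xi_\sigma''$ and $x_\sigma,x_\sigma',x_\sigma''$ is anti-triangular and non-singular. So the $3n$ covectors form a basis, as do the $3n$ vectors. Each $V_\sigma$ is killed by $3n-3$ of the covectors, so it has dimension $3$. This proves the statement near a generic point, and hence on all of $Z$.
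\end{proof}

\subsection{$\cO$ is a pseudo-conic}

Let $\cO'$ be the set of $(1-o(1))s$ elements of $\cO$ whose flags lie in $Z$. Let $L$ be the ring of endomorphisms of $V$ that preserve every element of $\cO'$. The projections onto the $V_i$ satisfy the linear equations defining $L$, and these equations are rational. So $\dim_{\Fp}L\ge n$.

Suppose that $e\in L$ is singular. Decomposing a vector of its kernel over three elements of $\cO'$, we find a non-zero $x\in X_a\in\cO'$ with $ex=0$. Fix two more elements $X_b,X_c$ of $\cO'$. For each further $X_k\in\cO'$, write $x=x_b+x_c+x_k$ in $X_b\oplus X_c\oplus X_k$. Then $ex_b=0$. The vectors $x_b$ are distinct for distinct $k$, because $(X_c+X_k)\cap(X_c+X_{k'})=X_c$. There are more than $s/p$ of them, so $e$ kills $X_b$. As $X_b$ was arbitrary, $e=0$. Hence $L$ is a finite division ring, and so a field. It acts on $X_a$, so $|L|=s$.

Now let $0\ne x\in X_k$, for any $X_k\in\cO$, and let $\lambda\in L^*$. If $\lambda x\notin\Omega$, then $\lambda x$ lies in $X_a+X_b$ for at least $(s-1)/2$ disjoint pairs $\{a,b\}$. One of these pairs lies in $\cO'\setminus\{X_k\}$. Then $x\in X_a+X_b$, which is impossible. So $Lx\subseteq\Omega$. A subspace contained in $\Omega$ lies in a single element, and hence $X_k=Lx$.

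Thus the elements of $\cO$ are $s+1$ points of the plane $\PG(V)=\PG(2,L)$, no three collinear. By Segre's theorem \cite{segre} they form a conic. This contradicts the choice of $\cO$, and proves the first statement of Theorem~\ref{main}.

Finally, a pseudo-oval of $\PG(3n-1,p^h)$ is also a pseudo-oval of $\PG(3nh-1,p)$. For $p>p_0(nh)$ it is a conic over the field of all endomorphisms that preserve its elements, and this field contains $\mathbb F_{p^h}$. This proves the second statement. \hfill$\square$

\section{Conclusion}

We have extended Segre's theorem to pseudo-ovals of order $p^n$, for every $n$ and all $p>p_0(n)$. In particular, in these orders every slice of a pseudo-oval is the Bruck-Bose image of a conic tangent to the line at infinity, and the associated spread is regular.

The compactness argument gives no explicit value for $p_0(n)$, and it would be useful to have one. Our method says nothing about the primes $p\le p_0(n)$. For example, it does not cover $\PG(5,3^h)$ for large $h$. Lemma~\ref{lem:comb} holds for every odd $p$, but Theorem~\ref{thm:leaf} and Lemma~\ref{lem:convex} both need the characteristic to be large compared with the dimension.

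\end{document}
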